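\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dimh}{\dim_{\mathcal H}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}

\title[Birkhoff averages on planar repellers]{Birkhoff averages on planar repellers: a variational principle and a dimension gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a conditional variational principle for the Hausdorff dimension of level sets of Birkhoff averages on every mixing $C^1$ surface repeller with a dominated splitting, and on every planar self-affine set with the strong open set condition. No grid structure, irreducibility or genericity is assumed. We also show that the principle does not extend to all planar repellers: for each finite $r$ there is a $C^r$ repeller in the plane whose Hausdorff dimension exceeds the supremum of the dimensions of its invariant measures.
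\end{abstract}
\maketitle

\section{Introduction and statement of results}

Let $\Lambda$ be a repeller for a $C^1$ map $T$ of a surface. Thus $\Lambda=T(\Lambda)$ is compact, it consists of the points whose forward orbits stay in a certain neighbourhood of it, and $DT$ expands all vectors over $\Lambda$ in a suitable Riemannian metric. For a continuous potential $\varphi$ we study the Hausdorff dimension of the set $\Lambda^\varphi_\alpha$ on which the Birkhoff averages of $\varphi$ tend to $\alpha$. For conformal maps it is given by a conditional variational principle, that is, by a supremum over invariant measures with mean $\alpha$ (see \cite{BS,Ol}).

For non-conformal maps such a principle was proved by Barral and Mensi \cite{BM} and Barral and Feng \cite{BF} on Bedford--McMullen carpets, and by Reeve \cite{Re} on the carpets of Lalley and Gatzouras \cite{LG}. Affine systems with typical translations are treated in \cite{JS,KR}. B\'ar\'any, Jordan, K\"aenm\"aki and Rams \cite{BJKR} dealt with strongly irreducible planar self-affine sets satisfying the strong open set condition, for interior values of $\alpha$.

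Already for $\varphi=0$ the principle is a substantial statement: it says that $\dimh\Lambda$ is the supremum of the dimensions of the invariant measures. Das and Simmons \cite{DS} disproved this in $\R^3$. In the plane it is known for carpets \cite{LG,Ba}, for the self-affine sets of \cite{BHR}, and for certain non-linear skew products \cite{GP,Lu}. Li, Pan, Tong and Xu \cite{LPTX} recently obtained it for generic surface repellers, and for $C^{1+\theta}$ repellers with a dominated splitting whose strong direction depends non-trivially on the past. We know of no earlier planar counterexample.

We work with two classes of systems.

\begin{defn}[Case (R)]
$\Lambda$ is a topologically mixing repeller for a $C^1$ surface map $T$, and it has a \emph{dominated splitting}: there is a continuous field $\mathcal C$ of closed cones (double sectors of angle in $(0,\pi)$) on $\Lambda$ with $D_xT(\mathcal C(x))\setminus\{0\}\subset\operatorname{int}\mathcal C(Tx)$. We put $X=\Lambda$, $\sigma=T|_\Lambda$ and $\Pi=\mathrm{id}$.
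\end{defn}

\begin{defn}[Case (S)]
$\Lambda$ is the attractor of finitely many invertible affine contractions $S_i(\xi)=M_i\xi+t_i$, $i\in I$, of $\R^2$, which satisfy the \emph{strong open set condition}: some bounded open set $O$ meeting $\Lambda$ contains the sets $S_i(O)$ disjointly. We let $\sigma$ be the shift on $X=I^\N$ and $\Pi:X\to\Lambda$ the natural projection.
\end{defn}

Let $\E$ be the set of ergodic $\sigma$-invariant probability measures. For a measure $\mu$ on $X$, let $\dimh\mu$ be the least dimension of a Borel set of full $\mu\circ\Pi^{-1}$ measure. Given $\varphi\in C(X,\R^d)$, write $A_n\varphi=\frac1n\sum_{k<n}\varphi\circ\sigma^k$ and
\[
\Lambda^\varphi_\alpha:=\Pi\{x\in X: A_n\varphi(x)\to\alpha\}.
\]
Let $\I$ be the compact convex set of integrals of $\varphi$ against invariant probability measures. By specification \cite{Si}, $\Lambda^\varphi_\alpha\neq\emptyset$ exactly when $\alpha\in\I$.

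\begin{theorem}\label{main}
In cases \textup{(R)} and \textup{(S)}, let $\varphi\in C(X,\R^d)$. For every $\alpha\in\I$,
\begin{equation}\label{cvp}
\dimh\Lambda^\varphi_\alpha=\lim_{\eps\to0}\sup\Big\{\dimh\mu:\mu\in\E,\ \Big|\int\varphi\,d\mu-\alpha\Big|<\eps\Big\}.
\end{equation}
If $\alpha$ lies in the relative interior of $\I$, then
\begin{equation}\label{exact}
\dimh\Lambda^\varphi_\alpha=\sup\Big\{\dimh\mu:\mu\in\E,\ \int\varphi\,d\mu=\alpha\Big\}.
\end{equation}
The map $\alpha\mapsto\dimh\Lambda^\varphi_\alpha$ is continuous on the relative interior of $\I$, and on all of $\I$ if $d=1$.
\end{theorem}

\begin{corollary}
In cases \textup{(R)} and \textup{(S)}, $\dimh\Lambda=\sup\{\dimh\mu:\mu\in\E\}$.
\end{corollary}

Case (S) covers Lalley--Gatzouras and Bara\'nski carpets and all other diagonal or triangular systems with the strong open set condition, however their projections overlap. We explain in Section \ref{rem} how to recover the formula of \cite{Re}. It is natural to hope that Theorem \ref{main} holds for every planar repeller. This is false.

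\begin{theorem}\label{gap}
For every $r\in\N$ there is a $C^r$ map $T:\R^2\to\R^2$ with a repeller $\Lambda$, on which $T$ is conjugate to a full shift and $DT$ is diagonal and locally constant, such that
\[
\dimh\Lambda>\sup\{\dimh\mu:\mu\text{ is a $T$-invariant probability measure on }\Lambda\}.
\]
\end{theorem}

Our systems have no columns in the sense of carpets. In their place we use families of cylinders that meet a thin tube around a Lipschitz graph, and we select these families greedily. We then choose scales by an idea of Bara\'nski \cite{Ba}, which is also central to \cite{Re}. The lower bound concatenates better and better approximations, as in \cite{GR,Re}. Adding short words to obtain cone conditions is familiar from \cite{AMS,MS}, and a topological argument for reaching the exact value $\alpha$ appears in \cite{BJKR}. For one class of triangular systems we quote a result of \cite{BHR}. The proof of Theorem \ref{gap} borrows from \cite{DS} the use of measures that change their behaviour at geometrically spaced times, but the source of the gap is non-linear.

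Section \ref{dim} introduces an auxiliary spectrum $D(\alpha)$. Sections \ref{low} and \ref{up} show that it bounds both sides of \eqref{cvp} from below and from above. Theorem \ref{gap} is proved in Section \ref{ex}, and Section \ref{rem} contains remarks and a question.

\section{Dimension lemmas}\label{dim}

Put $Q=[-1,1]^2$ and $K=\{v\in\R^2:v_1\ge|v_2|\}$. The singular values of a matrix $M$ are $\|M\|\ge\m(M)$. A set $\Gamma\subset\R^2$ is a \emph{$\delta$-tube} if
\[
|\xi_1-\zeta_1|\le|\xi_2-\zeta_2|+\delta\qquad\text{for all }\xi,\zeta\in\Gamma .
\]

\begin{lemma}\label{tube}
The $\eps$-neighbourhood of a $\delta$-tube is a $(\delta+4\eps)$-tube. For $k\in\N$, every $k\delta$-tube is a union of $k$ $\delta$-tubes.
\end{lemma}
\begin{proof}
The first claim is clear. If $\Gamma$ is a $k\delta$-tube, then $\gamma(y)=\sup_{\zeta\in\Gamma}(\zeta_1-|\zeta_2-y|)$ is $1$-Lipschitz and $0\le\gamma(\xi_2)-\xi_1\le k\delta$ on $\Gamma$. Divide $\Gamma$ according to the value of $\gamma(\xi_2)-\xi_1$.
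\end{proof}

For a $C^1$ embedding $f:2Q\to\R^2$ we consider two conditions.
\begin{itemize}
\item[$(H_a)$] For one choice of sign, $\pm Df(K)\subset K$ and $\pm Df(e_1)\in K+e^{-a}e_1$ throughout $2Q$.
\item[$(V_b)$] $\m(Df)\ge e^{-b}$ throughout $2Q$.
\end{itemize}

\begin{lemma}\label{maps}
\begin{enumerate}
\item[(i)] Under $(V_b)$, for $\xi\in Q$ the open disc $B(f(\xi),e^{-b})$ lies in $f(2Q)$, and $f^{-1}$ is $e^b$-Lipschitz on it.
\item[(ii)] Under $(H_a)$, the preimage of a $\delta$-tube is an $e^a\delta$-tube.
\item[(iii)] If both conditions hold and $|\det Df|\le e^{\theta-a-b}$, then the intersection of $f(Q)$ with an $e^{-b}$-tube can be covered by $16e^\theta$ discs of radius $e^{-b}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) A radius of the disc lifts to a path of length less than $1$, which stays in $2Q$. The Lipschitz bound follows since the disc is convex.

(ii) Suppose $\xi,\zeta\in2Q$ and $\zeta-\xi\in K+\delta'e_1$ with $\delta'>e^a\delta$. Integration along the segment gives $\pm(f(\zeta)-f(\xi))\in K+e^{-a}\delta'e_1$. So $f(\xi)$ and $f(\zeta)$ do not lie in a common $\delta$-tube.

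(iii) Take a maximal $e^{-b}$-separated subset of the intersection. The discs of radius $e^{-b}/2$ about its points are disjoint, and lie in $f(2Q)$ and in a $3e^{-b}$-tube. By (ii) the preimage of their union meets each horizontal line in a set of diameter at most $3e^{a-b}$, so has area at most $12e^{a-b}$. Hence the discs have total area at most $12e^{\theta-2b}$.
\end{proof}

We next describe the maps to which this will be applied. In case (R), fix $\delta_0>0$ so small that, for $x\in\Lambda$ and $n\ge1$, the local inverse of $T^n$ sending $T^nx$ to $x$ is defined on $B(T^nx,\delta_0)$, sends points of $\Lambda$ to $\Lambda$, and contracts at a uniform exponential rate. Restrictions of these maps are \emph{branches of order $n$}. A \emph{frame} is a smooth chart, centred at a point of $\Lambda$, which identifies $2Q$ with a set of diameter less than $\delta_0$. A \emph{loop} of length $n$ is a branch $f$ of order $n$ with $f(2Q)\subset Q$.

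In case (S), write $S_w=S_{w_1}\circ\dots\circ S_{w_n}$ and $M_w=M_{w_1}\cdots M_{w_n}$ for a word $w\in I^n$. A \emph{frame} is an affine chart, centred at a point of $\Lambda$, in which $2Q\subset O$. A \emph{loop} of length $n$ is a map $S_w$, $w\in I^n$, with $S_w(2Q)\subset Q$. The sets $S_w(2Q)$ all lie in one bounded set, so a long prefix $z'$ of a coding of the centre has the property that
\begin{equation}\label{prefix}
S_{z'w}\text{ is a loop for every word }w.
\end{equation}

In both cases, distinct loops of equal length have disjoint images $f(2Q)$. A sequence of loops $f_1,f_2,\dots$ codes a point $x\in X$ with $\{\Pi x\}=\bigcap_kf_1\circ\dots\circ f_k(Q)$. If $f$ has length $n$, let $\varphi(f)$ be the value of $A_n\varphi$ at the point coded by $f,f,\dots$. By uniform continuity, $A_n\varphi(x)=\varphi(f)+o(1)$ as $n\to\infty$, uniformly over all $x$ whose code begins with $f$.

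\begin{lemma}\label{charts}
In case \textup{(R)} there are frames $2Q_1,\dots,2Q_J$ and $N\in\N$ with the following properties.
\begin{enumerate}
\item[(i)] The sets $\frac12Q_j$ cover $\Lambda$, and for all $i,j$ some branch $c_{ij}$ of order $N$ maps $2Q_i$ into $\frac12Q_j$.
\item[(ii)] If a branch $g$ of order $n$ maps $2Q_i$ into $2Q_j$, then $\log\|Dg\|$ and $\log\m(Dg)$ vary by $o(n)$ over $2Q_i$, and $g$ satisfies $(H_a)$ and $(V_b)$ with $a=-\log\|Dg\|+o(n)$ and $b=-\log\m(Dg)+o(n)$. The errors are uniform in $g$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\HH$ be the closure of the complement of $\mathcal C$. It is strictly invariant under $(DT)^{-1}$. After decreasing $\delta_0$, we find continuous cone fields $\HH^-$ and $\HH^+$ near $\Lambda$, slightly narrower and slightly wider than $\HH$, such that every branch maps $\HH^+$ into $\HH^-$. Around each point of $\Lambda$ take a frame in which $\HH=K\cup-K$ at the centre, so small that throughout it
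\[
\HH^-\subset\{|v_2|\le\gamma|v_1|\}\subset K\cup-K\subset\HH^+
\]
for some $\gamma<1$. By compactness finitely many frames give the required cover. Every non-empty open subset of $\Lambda$ has an iterate equal to $\Lambda$, and the rest of (i) follows for large $N$.

The images under $Dg$ of the two edges of one half of $\HH^+$ lie in one half of $\HH^-$. A unit vector $v\in\HH^-$, or its negative, is a combination of these edges with coefficients bounded below, and so $|Dg(v)|\asymp\|Dg\|$. The same reasoning applies to $e_1$, whose image lies in $\{|v_2|\le\gamma|v_1|\}$. This gives $(H_a)$ with $e^{-a}\asymp\inf\|Dg\|$. It also shows that the norm is multiplicative along compositions of branches, up to a constant factor for each composition.

Cut $g$ into pieces of order $L$. Then $\log\|Dg\|$ is the sum of the corresponding terms for the pieces, up to $O(n/L)$. The successive images of $2Q_i$ shrink exponentially, so for fixed $L$ this sum varies by $o(n)$, by the uniform continuity of $DT$. As $L$ is arbitrary, $\log\|Dg\|$ varies by $o(n)$. The same holds for $\log|\det Dg|$, and hence for $\log\m(Dg)$.
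\end{proof}

Let $x\in\Lambda\cap\frac12Q_j$ and let $n$ be large. Choose $i$ with $T^nx\in Q_i$, and let $g:2Q_i\to2Q_j$ be the branch sending $T^nx$ to $x$. Then
\begin{equation}\label{follow}
f=c_{j1}\circ g\circ c_{1i}
\end{equation}
is a loop in the first frame, of length $n+2N$, with $\varphi(f)=A_n\varphi(x)+o(1)$.

In case (S), fix a word $z_0$ with $S_{z_0}(\Lambda)\subset O$. A \emph{pivot} is a word $z$, containing $z_0$ as a subword, such that $M_z$ has real eigenvalues with $|\lambda_1|>|\lambda_2|$. The fixed point of $S_z$ lies in $S_z(\Lambda)\subset O$. So $z$ has a frame in which $S_z=\diag(\lambda_1,\lambda_2)$. Matrix entries will refer to this frame.

\begin{lemma}\label{buffer}
Given a pivot $z$ and $C>0$, there is $l$ such that the following holds. If $|(M_w)_{11}|\ge\|M_w\|/C$, then $S_{z^lwz^l}$ is a loop satisfying $(H_a)$ and $(V_b)$ with $a=-\log\|M_w\|+O(1)$ and $b=-\log\m(M_w)+O(1)$.
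\end{lemma}
\begin{proof}
For large $l$ it is a loop, as in \eqref{prefix}. The other three entries of its matrix are at most $C|\lambda_2/\lambda_1|^l\le\frac14$ times the $(1,1)$ entry in modulus. This gives $(H_a)$, and $(V_b)$ is clear.
\end{proof}

From now on we use a fixed finite list of frames. In case (R) it consists of the first frame of Lemma \ref{charts}. In case (S) it consists of one arbitrary frame and the frames of the following pivots, whenever they exist. If the $M_i$ have no common invariant line, we choose any one pivot. Otherwise, for each common invariant line $V$, we choose one pivot whose first eigenline is $V$ and one whose second eigenline is $V$. The list is finite, because three invariant lines force every $M_i$ to be scalar. Fix $C_0$ such that the singular values of every long loop, of length $n$, lie in $[e^{-C_0n/2},e^{-2n/C_0}]$.

\begin{defn}
A \emph{block} is a non-empty set $W$ of loops of a common length $n$ in one frame, together with numbers $n/C_0\le a\le b\le C_0n$ and $p,q\ge0$, such that every $f\in W$ satisfies $(V_b)$, $\#W\ge e^{pa+qb}$, and one of the following holds.
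\begin{itemize}
\item \emph{First kind.} Every $f\in W$ satisfies $(H_a)$, and each $e^{-a}$-tube meets at most $e^{-pa}\#W$ of the sets $f(Q)$. In case (S) the frame is that of a pivot.
\item \emph{Second kind.} $p=0$ and $a=b$.
\end{itemize}
The \emph{value} of the block is $p+q$.
\end{defn}

\begin{lemma}\label{frost}
Let $W_1,W_2,\dots$ be blocks of one kind in one frame. Choose $f_k\in W_k$ uniformly and independently, and let $\nu$ be the law of the resulting point of $Q$. Given $t>0$, let $i$ and $j$ be maximal with $b_1+\dots+b_i\le t$ and $a_1+\dots+a_j\le t$. Then every Borel set $Z$ with $\diam Z<e^{-t}$ satisfies
\[
\nu(Z)\le\exp\Big(-\sum_{k\le i}q_kb_k-\sum_{k\le j}p_ka_k\Big).
\]
\end{lemma}
\begin{proof}
Note that $i\le j$. Given $f_1,\dots,f_{k-1}$, let $Z_k=(f_1\circ\dots\circ f_{k-1})^{-1}(Z)$. The random point can lie in $Z$ only if $f_k(Q)$ meets $Z_k$ for every $k$.

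Suppose $k\le i$ and $\diam Z_k<\exp(-t+b_1+\dots+b_{k-1})\le e^{-b_k}$. If $f_k(Q)$ meets $Z_k$, then $Z_k\subset f_k(2Q)$ by Lemma \ref{maps}(i), and the diameter bound passes to $Z_{k+1}$. So at most one choice of $f_k$ is possible, and its probability is at most $e^{-p_ka_k-q_kb_k}$. This finishes the proof for blocks of the second kind.

For the first kind, $Z$ is an $e^{-t}$-tube. By Lemma \ref{maps}(ii), $Z_k$ is an $e^{-a_k}$-tube for $i<k\le j$. So $f_k(Q)$ meets it with conditional probability at most $e^{-p_ka_k}$.
\end{proof}

Applied to a constant sequence, the lemma shows that values never exceed $2$. An \emph{$\alpha$-sequence} is a sequence of blocks $W_k$, of one kind and in one frame, with lengths $n_k\to\infty$, such that $\max_{f\in W_k}|\varphi(f)-\alpha|\to0$ and $(p_k,q_k)$ converges to some $(p,q)$. Its value is $p+q$. For $\alpha\in\I$, \eqref{prefix} and \eqref{follow} provide $\alpha$-sequences of one-element blocks. We define
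\[
D(\alpha):=\sup\{\text{values of $\alpha$-sequences}\},
\]
and we write $H(\alpha)$ for the right-hand side of \eqref{cvp}.

\section{Proof of the lower bound}\label{low}

Throughout this section we fix $\alpha\in\I$ and an $\alpha$-sequence $(W_k)$ of value $s=p+q$.

\begin{lemma}\label{moran}
$\dimh\Lambda^\varphi_\alpha\ge s$.
\end{lemma}
\begin{proof}
List $W_1$ repeated $r_1$ times, then $W_2$ repeated $r_2$ times, and so on, where $r_kn_k\ge kn_{k+1}$. The length of a block in this list is negligible compared with the total length of its predecessors. Hence every coded point has Birkhoff average $\alpha$. For the same reason the two sums in Lemma \ref{frost} equal $(q+o(1))t$ and $(p+o(1))t$. The mass distribution principle completes the proof.
\end{proof}

To obtain ergodic measures with a prescribed mean, we need loops which pull the average in any given direction.

\begin{lemma}\label{pad}
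After replacing $(W_k)$ by another $\alpha$-sequence of value $s$, there is $c>0$ with the following property. For every $\beta\in\I$ and all large $k$ there is a one-element block $\{h_k\}$, of the same kind and in the same frame as $W_k$, whose length $m_k$ is at most $n_k/c$, and such that
\[
m_k(\varphi(h_k)-\alpha)=\tau_kn_k(\beta-\alpha)+o(n_k)\qquad\text{with }\tau_k\ge c .
\]
\end{lemma}
\begin{proof}
Choose $x\in X$ with $A_n\varphi(x)\to\beta$. One-element blocks will have exponents $p=q=0$. In case (R) use \eqref{follow} with $n=n_k$. In case (S), for blocks of the second kind, use \eqref{prefix} with $w=x|n_k$. It remains to treat blocks of the first kind in case (S). Let $z$ be the pivot of their frame.

Suppose first that $\log(\|M_w\|/\m(M_w))=o(n_k)$ uniformly over $S_w\in W_k$. Since $\|M_w\|\ge e^{-a_k}$, these loops satisfy $(V_{b_k'})$ for some $b'_k\in[a_k,b_k]$ with $b_k'=a_k+o(n_k)$. So $W_k$ is a block of the second kind with value $(p_k+q_k)a_k/b'_k\to s$, and we are in the previous situation.

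Otherwise, along a subsequence, $W_k$ contains a loop $S_w$ with $\m(M_w)\le e^{-c_1n_k}\|M_w\|$, where $c_1>0$. By $(H_a)$ no entry of $M_w$ exceeds the $(1,1)$ entry in modulus. Put $B=M_{wz}$, and define the column $u=(1,B_{21}/B_{11})^{T}$ and the row $\ell=(1,B_{12}/B_{11})$. Their entries have modulus at most $1$, and
\[
B=B_{11}\big(u\ell+O(e^{-c_1n_k})\big),\qquad \ell u\ge1-|\lambda_2/\lambda_1|>0 .
\]
Let $v=x|\lfloor c_2n_k\rfloor$ and $P=M_v$, where $c_2>0$ is independent of $x$ and so small that $|\det P|\ge e^{-c_1n_k/2}$. The Cayley--Hamilton theorem gives
\[
(\det P)\,\ell u=(\operatorname{tr}P)\,\ell Pu-\ell P^2u .
\]
As $\|P\|$ is bounded, there is $j\in\{1,2\}$ for which $|\ell P^ju|$ is at least a constant times $e^{-c_1n_k/2}$. Therefore
\[
BP^jB=B_{11}^2(\ell P^ju)\,(u\ell+o(1)),
\]
and Lemma \ref{buffer} applies, with $C=3$, to the word $wzv^jwz$. The resulting loop $h_k$ has the required properties, with $\tau_k=jc_2$.
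\end{proof}

\begin{lemma}\label{erg}
There are $c',C>0$ such that the following hold for every $R\in\N$.
\begin{enumerate}
\item[(i)] $H(\alpha')\ge s-C/R$ for all $\alpha'\in\alpha+(c'/R)(\I-\alpha)$.
\item[(ii)] If $\alpha$ is in the relative interior of $\I$, then some $\mu\in\E$ satisfies $\int\varphi\,d\mu=\alpha$ and $\dimh\mu\ge s-C/R$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $\beta_0,\dots,\beta_e\in\I$ and a large $k$. Let $h^j$, $m^j$, $\tau^j$ be given by Lemma \ref{pad} for $\beta_j$, and let $\pi=(\pi_0,\dots,\pi_e)$ be a probability vector. A random \emph{group} consists of $R$ independent uniform elements of $W_k$, followed by one loop which equals $h^j$ with probability $\pi_j$. Let $\nu_\pi$ be the law of the point of $X$ coded by an independent sequence of groups.

Form the tower over the Bernoulli shift on groups whose height is the length of the first group. It is ergodic and factors onto a measure $\mu_\pi\in\E$. This measure depends continuously on $\pi$ and dominates a multiple of $\nu_\pi$.

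Condition on the choices of the $h^j$ and apply Lemma \ref{frost}. In each group the last loop contributes a proportion $O(1/R)$ to the sums of the $a$'s and of the $b$'s. So for large $k$ the conditional measure of a set of diameter $\delta$ is $O(\delta^{s-C/R})$, uniformly in the conditioning. Hence $\dimh\mu_\pi\ge s-C/R$.

As $k\to\infty$ we have, uniformly in $\pi$,
\[
\int\varphi\,d\mu_\pi-\alpha=F(\pi)+o(1),\qquad
F(\pi):=\frac{\sum_j\pi_j\tau^jn_k(\beta_j-\alpha)}{Rn_k+\sum_j\pi_jm^j}.
\]
The image of $F$ is the convex hull of the points $\gamma_j(\beta_j-\alpha)$, where $\gamma_j=\tau^jn_k/(Rn_k+m^j)\ge c'/R$. Taking $e=1$, $\beta_0=\alpha$ and $\beta_1$ arbitrary proves (i).

For (ii), let the $\beta_j$ be the vertices of a simplex in $\I$, of the same dimension as $\I$, with $\alpha$ in its relative interior. Then $F$ is a homeomorphism onto a simplex, which contains a ball about $0$ in the span of $\I-\alpha$ whose radius does not depend on $k$. The error $G(\pi)=\int\varphi\,d\mu_\pi-\alpha-F(\pi)$ is continuous, and for large $k$ it takes values in this ball. By Brouwer's theorem $-G\circ F^{-1}$ has a fixed point $F(\pi)$ in the ball, and then $\int\varphi\,d\mu_\pi=\alpha$.
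\end{proof}

Lemmas \ref{moran} and \ref{erg}(i) give
\begin{equation}\label{lower}
\dimh\Lambda^\varphi_\alpha\ge D(\alpha)\qquad\text{and}\qquad H(\alpha)\ge D(\alpha).
\end{equation}

\section{Proof of the upper bound}\label{up}

We must extract blocks of large value from any set of large dimension. The next lemma is the main step. In it, all error terms are uniform in $y$.

\begin{lemma}\label{key}
Fix a frame (that of a pivot in case \textup{(S)}) and a set $Y\subset Q$. Suppose that to each $y\in Y$ and $n\ge n_0$ is assigned a loop $f_{y,n}$ of length $n+O(1)$. Suppose that each loop $f$ which occurs, of length $l$ say, comes with integers $l/C_0\le a(f)\le b(f)\le C_0l$. Put $Y_f=\{y:f_{y,n}=f\text{ for some }n\}$ and assume that:
\begin{enumerate}
\item $f$ satisfies $(H_{a(f)})$ and $(V_{b(f)})$;
\item $\diam(Y_f\cup f(Q))\le e^{-a(f)+o(l)}$;
\item the intersection of $Y_f$ with any $e^{-b(f)}$-tube can be covered by $e^{o(l)}$ discs of radius $e^{-b(f)}$;
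\item $b(f_{y,n+1})-b(f_{y,n})=o(n)$.
\end{enumerate}
If $0<s<\dimh Y$, then there are arbitrarily long blocks of the first kind, made of loops $f_{y,n}$, with value at least $s$.
\end{lemma}
\begin{proof}
Suppose not. Divide the long loops that occur into \emph{classes} according to their length and the values of $a$ and $b$. Call a subset of a class a \emph{column} if its sets $f(Q)$ all meet one $e^{-a}$-tube. From each class remove a column $V_1$ of maximal size, then a column $V_2$ of maximal size in what remains, and so on until nothing is left. Give each $f\in V_j$ the \emph{label} $\kappa(f)=\lfloor\log\#V_j\rfloor$.

Let $V_j$ be the first column with label $\kappa$, and put $W=V_j\cup V_{j+1}\cup\cdots$. By maximality, an $e^{-a}$-tube meets at most $\#V_j$ of the sets $f(Q)$, $f\in W$. So $W$ is a block of the first kind with
\[
q=\frac{\log\#V_j}{b},\qquad p=\frac{\log(\#W/\#V_j)}{a}.
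\]
By assumption $p+q<s$. Thus $\kappa<sb$ and $\#W<e^{\kappa+1}e^{(s-\kappa/b)a}$. Consequently, within each class:
\begin{itemize}
\item[(A)] at most $e^{1+(s-\kappa/b)a}$ of the columns $V_i$ have label $\kappa$;
\item[(B)] an $e^{-a}$-tube meets at most $e^{\kappa+1}$ sets $f(Q)$ with label $\kappa$.
\end{itemize}

For $y\in Y$ put $q_n(y)=\kappa(f_{y,n})/b(f_{y,n})\in[0,s]$. Let $k=k(y,n)$ be the least index with $b(f_{y,k})\ge a(f_{y,n})$. Then $k\asymp n$, and $b(f_{y,k})=a(f_{y,n})+o(n)$ by (4). Fix $\eps>0$ and set
\[
Y^n=\{y\in Y:q_{k(y,n)}(y)\le q_n(y)+\eps\}.
\]
By considering times at which $q_n(y)$ approaches its upper limit, we see that every $y\in Y$ lies in infinitely many $Y^n$.

Split $Y^n$ according to the classes and labels of $f_{y,n}$ and $f_{y,k}$. The number of parts is polynomial in $n$. Consider one part, with data $(a,b,\kappa)$ at time $n$ and $(a',b',\kappa')$ at time $k$. We have
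\[
b'=a+o(n),\qquad \kappa'/b'\le\kappa/b+\eps .
\]
By (A), (2) and Lemma \ref{tube}, the part is covered by $e^{(s-\kappa/b)a+o(n)}$ tubes of width $e^{-b'}$. Let $\Gamma$ be one of them, and let $f$ be a loop in the second class for which $Y_f$ meets $\Gamma$. By (2), $f(Q)$ meets the $e^{-a'+o(n)}$-neighbourhood of $\Gamma$. Since $a'\le b'$, this neighbourhood is a union of $e^{o(n)}$ tubes of width $e^{-a'}$. By (B), at most $e^{\kappa'+o(n)}$ such loops have label $\kappa'$. Using (3), we cover the part by
\[
\exp\big((s-\kappa/b)a+\kappa'+o(n)\big)\le\exp\big((s+\eps)b'+o(n)\big)
\]
discs of radius $e^{-b'}$.

The $(s+2\eps)$-th powers of the radii, summed over all parts of $Y^n$, therefore total at most $e^{-\eps n/C_0+o(n)}$. This is summable in $n$. Hence $\dimh Y\le s+2\eps$, which is a contradiction for small $\eps$.
\end{proof}

For triangular matrices with diagonal entries $\lambda,\lambda'$, put $\psi_s=|\lambda|^s$ if $0\le s\le1$ and $\psi_s=|\lambda||\lambda'|^{s-1}$ if $1\le s\le2$. We shall use the following result of B\'ar\'any, Hochman and Rapaport.

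\begin{lemma}[{\cite[Proposition 6.6]{BHR}}]\label{bhr}
Suppose that a planar affine system satisfies the strong open set condition, and that its matrices $\left(\begin{smallmatrix}\lambda_j&*\\0&\lambda_j'\end{smallmatrix}\right)$ have $0<\lambda_j'<\lambda_j<1$ and are not simultaneously diagonalisable. Then the dimension of each of its self-affine measures is the minimum of $2$ and the Lyapunov dimension. In particular, if $0<s<2$ and $\sum_j\psi_s(j)\ge1$, then the attractor has dimension at least $s$.
\end{lemma}

(For the last sentence take weights proportional to $\psi_s(j)$.)

\begin{lemma}\label{extract}
Let $E\subset X$ be a set on which $\limsup_n|A_n\varphi-\alpha|<\eps$, and let $0<s<\dimh\Pi E$. Then there are arbitrarily long blocks of value at least $s$ all of whose loops satisfy $|\varphi(f)-\alpha|<3\eps$.
\end{lemma}
\begin{proof}
We use the countable stability of dimension freely. In particular we may assume that $|A_n\varphi-\alpha|<\eps$ on $E$ for all $n\ge n_0$.

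\emph{Case \textup{(R)}.} We may assume $E\subset\frac12Q_j$. Put $Y=c_{j1}(E)$, and for $y=c_{j1}(x)$ let $f_{y,n}$ be the loop \eqref{follow}. Lemma \ref{charts}(ii) gives (1) of Lemma \ref{key}, with
\[
a(f_{y,n})=\log\m(D_xT^n)+o(n),\qquad b(f_{y,n})=\log\|D_xT^n\|+o(n),
\]
and (4) follows. The branch $G=c_{j1}\circ g$ in \eqref{follow} is determined by $f$ and $i$. So $Y_f$ lies in the union of at most $J$ sets $G(Q_i)$, each containing $f(Q)$. Applying Lemmas \ref{charts}(ii) and \ref{maps}(iii) to $G$ gives (2) and (3). Now use Lemma \ref{key}.

\emph{Case \textup{(S)}.} We divide $E$ into three parts. The projection of at least one of them has dimension greater than $s$, and we treat each possibility in turn. Write $M^n=M_{\omega|n}$ for $\omega\in E$.

\emph{Step 1: points with $\liminf\frac1n\log(\|M^n\|/\m(M^n))=0$.} Choose $s<s_1<s_2$ below the dimension of this part, and a small $\theta>0$. Let $V(n,b)$, $b\in\N$, be the set of prefixes $w\in I^n$ of its points with $e^{-b}\le\m(M_w)<e^{1-b}$ and $\|M_w\|\le e^{\theta n}\m(M_w)$. Every point has infinitely many such prefixes, and $\diam S_w(\Lambda)=O(e^{\theta n-b})$. If $\#V(n,b)\le e^{s_1b}$ for all large $n$ and all $b$, then the $s_2$-th powers of these diameters have a finite sum, provided $\theta$ is small. This is impossible. So $\#V(n,b)>e^{s_1b}$ for arbitrarily large $n$ and suitable $b$. The loops $S_{z'w}$, $w\in V(n,b)$, of \eqref{prefix} then form a block of the second kind with value at least $s$.

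For every other point, $\m(M^n)/\|M^n\|$ decays exponentially. The angle between the major axes of the ellipses $M^n(B(0,1))$ and $M^{n+1}(B(0,1))$ is at most a constant times this ratio. So the axes converge exponentially fast to a line $u(\omega)$, and every limit point $L$ of $M^n/\|M^n\|$ has rank one and image $u(\omega)$.

\emph{Step 2: adapted points.} Call $\omega$ \emph{adapted} if there are a pivot $z$ in our list, a word $c$ and $C>0$ such that, for every large $n$, some word $c_n$ of length $0$ or $1$ satisfies
\[
|(M_{c\,(\omega|n)\,c_n})_{11}|\ge\|M^n\|/C .
\]
We may assume that $z$, $c$, $C$ and the threshold for $n$ are the same for all points of this part, which we call $E'$. Take $l$ from Lemma \ref{buffer} and put $Y=S_{z^lc}(\Pi E')$. For each $y\in Y$ choose a corresponding $\omega\in E'$, and set $f_{y,n}=S_{z^lc(\omega|n)c_nz^l}$. Lemma \ref{buffer} gives (1) and (4) of Lemma \ref{key}. Moreover $Y_f\subset f(\rho Q)$ for a fixed $\rho\ge1$. This gives (2), and (3) follows from Lemma \ref{maps}(iii) applied to $\xi\mapsto f(\rho\xi)$. So Lemma \ref{key} provides the required blocks.

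We now identify the points left over by Steps 1 and 2. Suppose first that the $M_i$ have no common invariant line. Then every line is moved by some $M_i$. For a limit $L$ as above, one of the lines $M_{z_0}u(\omega)$, $M_{z_0i}u(\omega)$, $i\in I$, differs from $\ker L$. So $M_vL$ has non-zero trace for some $v\in\{z_0\}\cup z_0I$, and $v(\omega|n)$ is a pivot for suitable $n$. Thus our list contains a pivot. In its frame choose $c$ with $M_cu(\omega)\ne\R e_2$, and $i$ with $M_ie_1\notin\R e_1$. For every limit $L$ the first row of $M_cL$ is non-zero, so $(M_cL)_{11}$ and $(M_cLM_i)_{11}$ do not both vanish. By compactness $\omega$ is adapted.

Suppose next that $V$ is a common invariant line. Let $\lambda(w)$ and $\lambda'(w)$ be the eigenvalues of $M_w$ on $V$ and on $\R^2/V$. If $u(\omega)\ne V$, then every limit $L$ acts non-trivially on $\R^2/V$, so $|\lambda'(\omega|n)|\asymp\|M^n\|$. It follows that $z_0(\omega|n)$ is, for large $n$, a pivot with second eigenline $V$. In the frame of any such pivot $(M_w)_{11}=\lambda'(w)$, so $\omega$ is adapted.

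\emph{Step 3: the remaining points.} These can occur only if there is exactly one common invariant line $V$, and they satisfy $u(\omega)=V$. Take $V$ horizontal. Expanding the off-diagonal entry gives
\[
\|M^n\|\le Cn\,|\lambda'(\omega|n)|\max_{0\le k\le n}\Big|\frac{\lambda(\omega|k)}{\lambda'(\omega|k)}\Big| ,
\]
where $C$ depends only on the system. Since $u(\omega)=V$, the bottom row of $M^n$ is exponentially small compared with $\|M^n\|$. So the maximum tends to infinity, and it is attained at $k=n$ infinitely often.

Fix a large constant $C_1$. Let $V_n$ be the set of prefixes $w\in I^n$ of the remaining points with $\|M_w\|\le Cn|\lambda(w)|$ and $|\lambda(w)|\ge C_1|\lambda'(w)|$. We have shown that each point has a prefix in infinitely many $V_n$. For $w\in V_n$ and $0<t\le2$, the usual cover of an ellipse by discs shows that $S_w(\Lambda)$ has $t$-dimensional Hausdorff content $O(n\psi_t(w))$. Choose $s_1>s$ below the dimension of this part. Then $\sum_{w\in V_n}\psi_{s_1}(w)$ is unbounded in $n$, since otherwise $\sum_nn\sum_{w\in V_n}\psi_t(w)$ would converge for all $t\in(s_1,2]$.

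We can therefore take $n$ arbitrarily large so that
\[
\J_0=\{iz_0w,\ z_0wi: i\in I,\ w\in V_n\}
\]
satisfies $\sum_{v\in\J_0}\psi_{s_1}(v)\ge2$. If $C_1$ is large, $|\lambda|>|\lambda'|$ on $\J_0$. Let $\J$ consist of the words $vv'$ where $v,v'\in\J_0$ have the same pair of signs of $\lambda,\lambda'$. Then $\lambda>\lambda'>0$ on $\J$, and $\sum_{\J}\psi_{s_1}\ge\frac14\cdot2^2=1$. The words of $\J$ have equal length and contain $z_0$, so they satisfy the strong open set condition.

Their matrices have no common invariant line $V'\ne V$. Indeed, $\J$ contains $vv$ for every $v\in\J_0$, so $V'$ would be the second eigenline of both $M_{z_0wi}$ and $M_{iz_0w}=M_iM_{z_0wi}M_i^{-1}$. This would give $M_iV'=V'$ for all $i$.

By Lemma \ref{bhr}, the set $E''=\J^\N\subset X$ satisfies $\dimh\Pi E''\ge s_1>s$. For large $n$ we have $\limsup_k|A_k\varphi-\alpha|<2\eps$ on $E''$. Along each $\omega\in E''$ the ratio $|\lambda'/\lambda|$ decays geometrically, so $\|M_{\omega|k}\|=O(|\lambda(\omega|k)|)$. The words of $\J$ are pivots with first eigenline $V$. So our list contains such a pivot, and in its frame $(M_w)_{11}=\lambda(w)$. Thus every point of $E''$ is adapted, and Step 2 applied to $E''$ completes the proof.
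\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $0<s<\max\{\dimh\Lambda^\varphi_\alpha,H(\alpha)\}$. For every $\eps>0$ there is a set $E$ as in Lemma \ref{extract}: take either the level set itself, or the set of generic points of a suitable ergodic measure. There are finitely many frames and two kinds of block, and values are bounded. So, letting $\eps\to0$ and passing to a subsequence, we obtain an $\alpha$-sequence of value at least $s$. Together with \eqref{lower} this gives
\[
\dimh\Lambda^\varphi_\alpha=D(\alpha)=H(\alpha),
\]
which is \eqref{cvp}. Lemma \ref{erg}(ii) now gives \eqref{exact}.

The function $H$ is upper semicontinuous by its definition. If $\alpha$ is in the relative interior of $\I$, or if $d=1$, then $\alpha+(c'/R)(\I-\alpha)$ is a neighbourhood of $\alpha$ in $\I$ for every large $R$. So $H$ is lower semicontinuous at $\alpha$, by Lemma \ref{erg}(i).
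\end{proof}

\section{A repeller with a dimension gap}\label{ex}

We now prove Theorem \ref{gap}. There will be two types of letter, which contract most strongly in different directions. At each change of type, digits of one coordinate are copied into the other. The copies are spread out so thinly that they do not affect the derivative on $\Lambda$. Repeated copying makes certain digits visible much earlier than the derivative predicts, but only along sequences with long runs of one type. Invariant measures cannot exploit this.

Fix $r\in\N$ and put
\[
\rho=r+1,\qquad L=50\rho^3,\qquad m=3^L,\qquad N=2(m+1)^2 .
\]
Let $\A=\{1,\dots,m\}^L$, $\B=\{1,\dots,m\}$ and $\Sigma=(\A\sqcup\B)^\N$. The \emph{type} of a letter is $\A$ or $\B$, and a \emph{run} is a maximal string of consecutive letters of one type. Let $\ell_\A(\omega),\ell_\B(\omega)\in\{0,1,\dots,\infty\}$ be the numbers of initial letters of $\omega$ of each type.

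We attach to $\omega\in\Sigma$ four strings $x,u,y,v\in\{0,\dots,m\}^\N$. For $a\in\A$ and $b\in\B$ they obey the rules
\begin{align*}
x(a\omega)&=1\cdot x(\omega), & x(b\omega)&=0^L\cdot x(\omega),\\
u(a\omega)&=0\cdot(u(\omega)+\Phi(\omega)), & u(b\omega)&=0^L\cdot u(\omega),\\
y(a\omega)&=a\cdot y(\omega), & y(b\omega)&=0\cdot y(\omega),\\
v(a\omega)&=0^L\cdot v(\omega), & v(b\omega)&=b\cdot(v(\omega)+\Psi(\omega)).
\end{align*}
Here the dot is concatenation, addition is entrywise, and
\[
\Phi(\omega)_{\rho k}=v(\omega)_k\ \text{ if }\rho k\le L\ell_\B(\omega),\qquad
\Psi(\omega)_{\rho k}=u(\omega)_k\ \text{ if }\rho k\le L\ell_\A(\omega),
\]
all other entries of $\Phi$ and $\Psi$ being zero. The string $u(\omega)$ begins with $L\ell_\B(\omega)$ zeros and $v(\omega)$ begins with $L\ell_\A(\omega)$ zeros. So two non-zero entries are never added. By induction on $k$, the rules define the strings uniquely, and:
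\begin{itemize}
\item[$(*)$] the first $k$ entries of $x$, $u$ and $v$ depend only on the types of the first $k$ letters and on the $\B$-letters among them.
\end{itemize}

An $\A$-letter occupies one position in $x,u$ and $L$ positions in $y,v$. For a $\B$-letter it is the other way round. We call the total numbers of positions occupied by a word its \emph{horizontal} and \emph{vertical depth}. The string $y$ shows the types and the $\A$-letters, and $v$ shows each $\B$-letter at its own position. Hence the map
\[
\Pi(\omega)=\big(\langle x,u\rangle,\langle y,v\rangle\big),\qquad \langle x,u\rangle:=\sum_{k\ge1}2\big((m+1)x_k+u_k\big)N^{-k},
\]
is a continuous injection. Put $\Lambda=\Pi(\Sigma)$. A \emph{$k$-square} is a set of points with prescribed first $k$ entries in all four strings. The digits above are even and at most $N-2$. So, in the maximum norm, a $k$-square has diameter at most $N^{-k}$, and distinct $k$-squares are at least $N^{-k}$ apart.

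\begin{lemma}\label{smooth}
$\Lambda$ is a repeller for a $C^r$ map $T$ with $T\circ\Pi=\Pi\circ\sigma$. The derivative of $T$ at $\Pi\omega$ is $\diag(N,N^L)$ if $\omega_1\in\A$, and $\diag(N^L,N)$ if $\omega_1\in\B$.
\end{lemma}
\begin{proof}
The rules give $\Pi(i\omega)=M_i\Pi(\omega)+t_i+g_i(\Pi\omega)$ with constant vectors $t_i$, where
\begin{align*}
M_a&=\diag(N^{-1},N^{-L}), & g_a&=N^{-1}(\langle0,\Phi\rangle,0),\\
M_b&=\diag(N^{-L},N^{-1}), & g_b&=N^{-1}(0,\langle0,\Psi\rangle).
\end{align*}
The first $k$ entries of $x$ and $y$ determine $\min\{\ell_\A,k\}$ and $\min\{\ell_\B,k\}$. Since $L\ge\rho$, the first $\rho k$ entries of $\Phi$ and $\Psi$ are therefore constant on each $k$-square. Hence
\[
|g_i(\xi)-g_i(\zeta)|\le C|\xi-\zeta|^{r+1}\qquad(\xi,\zeta\in\Lambda).
\]
By Whitney's extension theorem \cite{Wh}, $g_i$ extends to a $C^r$ map of $\R^2$ whose derivatives of orders $1,\dots,r$ vanish on $\Lambda$.

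The map $S_i(\xi)=M_i\xi+t_i+g_i(\xi)$ is injective on $\Lambda$ and has derivative $M_i$ there, and the sets $S_i(\Lambda)$ partition $\Lambda$. So on a small neighbourhood $U$ of $\Lambda$ the $S_i$ are diffeomorphisms, have disjoint images in $U$, and at least halve the distance to $\Lambda$. Put $T=S_i^{-1}$ on $S_i(U)$. A point whose orbit stays in $\bigcup_iS_i(U)$ has distance zero from $\Lambda$. Finally, a cut-off away from $\Lambda$ extends $T$ to $\R^2$.
\end{proof}

\begin{lemma}\label{measures}
Every invariant probability measure $\mu$ satisfies
\[
\dimh\mu\le\frac{(1+1/L)\log m+\log2}{\log N}.
\]
\end{lemma}
\begin{proof}
Let $G$ consist of $\A^\N$, $\B^\N$ and the sequences in which the run containing the $n$th letter has length $o(n)$. By Birkhoff's theorem $G$ has full measure for every ergodic measure, and hence for every invariant measure.

Fix $\eps>0$ and $\omega\in G$, and let $t$ be a large integer. Let $w$ and $w'$ be the longest prefixes of $\omega$ of horizontal and of vertical depth, respectively, at most $(1+\eps)t$. We claim that the first $t$ entries of $x,u$ are determined by the types and $\B$-letters of $w$, and that the first $t$ entries of $y,v$ are determined by $w'$.

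This is clear for $x$ and $y$, and also when $\omega$ has only one type of letter, since nothing is then copied. Otherwise, consider a position $k\le t$ of $u$. It belongs to a run $\omega_{j+1}\cdots\omega_{j+\ell}$ with $\ell=o(t)$. The entry $u_k$ is either automatically zero, or one of the first $L\ell$ entries of $\Phi(\sigma^j\omega)$. By $(*)$ it is determined by the types and $\B$-letters of $\omega|(j+L\ell)$. This prefix has horizontal depth at most $t+o(t)$. The argument for $v$ is the same, and the claim follows.

There are at most $2^{(1+\eps)t+1}$ choices for the types needed to specify $w$ and $w'$. Given these, there are at most $m^{(1+\eps)t}$ choices for $w'$, and at most $m^{(1+\eps)t/L}$ for the $\B$-letters of $w$. So there is a family of at most $2\,(2m^{1+1/L})^{(1+\eps)t}$ $t$-squares such that each point of $\Pi G$ is covered by this family for all large $t$. Letting $\eps\to0$ bounds $\dimh\Pi G$ as required.
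\end{proof}

\begin{lemma}\label{set}
$\dimh\Lambda\ge(1+2/L)\log m/\log N$.
\end{lemma}
\begin{proof}
Let $\nu$ be the law of $\Pi\omega$ for $\omega=B_1A_1B_2A_2\cdots$, where $B_n\in\B^{4^n}$ and $A_n\in\A^{2\cdot4^n}$ are uniform and independent. We regard a $\B$-letter as one symbol and an $\A$-letter as $L$ symbols from $\{1,\dots,m\}$. All these symbols are independent.

Let $n\ge2$ and $k\le4^{n+1}$. We follow the $k$th letter of $B_{n+1}$ through three copies.
\begin{itemize}
\item It is entry $k$ of $v(B_{n+1}A_{n+1}\cdots)$. Since $\rho k\le L4^{n+1}$, it is entry $k_1=2\cdot4^n+\rho k\le6\rho4^n$ of $u(A_nB_{n+1}\cdots)$.
\item Since $\rho k_1\le2L4^n$, it is entry $k_2=4^n+\rho k_1\le7\rho^24^n$ of $v(B_nA_n\cdots)$.
\item Since $\rho k_2\le L4^n$, it is entry $h_n+\rho k_2$ of $u(\omega)$. Here $h_n\le(L+2)4^n/3$ is the horizontal depth of $B_1A_1\cdots B_{n-1}A_{n-1}$.
\end{itemize}
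As $(L+2)/3+7\rho^3\le L/2$, the whole of $B_{n+1}$ can be read from the first $t_n:=L4^n/2$ entries of $u(\omega)$. On the other hand, the vertical depth of $B_1A_1\cdots B_nA_n$ is at least $2L4^n=t_{n+1}$.

Let $t_n\le t\le t_{n+1}$. The first $t$ entries of $y$ and $v$ determine $t$ symbols, all of which precede $B_{n+1}$. The first $t$ entries of $u$ determine a further $4^{n+1}\ge2t/L$ symbols. So every $t$-square has $\nu$-measure at most $m^{-(1+2/L)t}$. A set of diameter less than $N^{-t}$ meets at most one $t$-square, and the mass distribution principle applies.
\end{proof}

Since $\frac1L\log m=\log3>\log2$, Lemmas \ref{smooth}, \ref{measures} and \ref{set} prove Theorem \ref{gap}.

\section{Remarks}\label{rem}

A Lalley--Gatzouras system satisfies the strong open set condition with $O=(0,1)^2$, or with a larger rectangle if $\Lambda$ lies in a side of the square. For ergodic $\mu$, the dimension $\dimh\mu$ is the Ledrappier--Young expression $D_{LY}(\mu)$ of \cite{Re}, by \cite{FH}. The function $D_{LY}$ is upper semicontinuous, and every invariant measure is a limit of ergodic measures along which $D_{LY}$ converges to its value \cite[Sections 3 and 4]{Re}. So the right-hand side of \eqref{cvp} equals the supremum of $D_{LY}(\mu)$ over invariant $\mu$ with $\int\varphi\,d\mu=\alpha$. This is the main theorem of \cite{Re}.

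Theorem \ref{gap} shows that domination cannot be dropped in case (R). It also shows that in case (S) it is not enough for the derivative to be locally constant on $\Lambda$. The failure is not confined to constant potentials. If $\varphi(\omega)$ is the indicator that the first symbol of $\omega_1$ is $1$, then the measure $\nu$ of Lemma \ref{set} is carried by $\Lambda^\varphi_{1/m}$. So both \eqref{cvp} and \eqref{exact} fail at the interior point $\alpha=1/m$. By \cite{DS}, Theorem \ref{main} also fails for self-affine sets in $\R^3$.

Our construction needs the ratio $L$ of the two contraction exponents to grow with $r$, and it does not produce a $C^\infty$ example. We do not know whether \eqref{cvp} holds for every mixing $C^\infty$, or real analytic, planar repeller.

\begin{thebibliography}{99}
\bibitem{AMS} H. Abels, G. Margulis and G. Soifer, \textit{Semigroups containing proximal linear maps}. Israel J. Math. 91 (1995).
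\bibitem{Ba} K. Bara\'nski, \textit{Hausdorff dimension of the limit sets of some planar geometric constructions}. Adv. Math. 210 (2007).
\bibitem{BHR} B. B\'ar\'any, M. Hochman and A. Rapaport, \textit{Hausdorff dimension of planar self-affine sets and measures}. Invent. Math. 216 (2019).
\bibitem{BJKR} B. B\'ar\'any, T. Jordan, A. K\"aenm\"aki and M. Rams, \textit{Birkhoff and Lyapunov spectra on planar self-affine sets}. Int. Math. Res. Not. (2021). arXiv:1805.08004.
\bibitem{BF} J. Barral and D.-J. Feng, \textit{Weighted thermodynamic formalism on subshifts and applications}. Asian J. Math. 16 (2012).
\bibitem{BM} J. Barral and M. Mensi, \textit{Multifractal analysis of Birkhoff averages on `self-affine' symbolic spaces}. Nonlinearity 21 (2008).
\bibitem{BS} L. Barreira and B. Saussol, \textit{Variational principles and mixed multifractal spectra}. Trans. Amer. Math. Soc. 353 (2001).
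\bibitem{DS} T. Das and D. Simmons, \textit{The Hausdorff and dynamical dimensions of self-affine sponges: a dimension gap result}. Invent. Math. 210 (2017).
\bibitem{FH} D.-J. Feng and H. Hu, \textit{Dimension theory of iterated function systems}. Comm. Pure Appl. Math. 62 (2009).
\bibitem{GP} D. Gatzouras and Y. Peres, \textit{Invariant measures of full dimension for some expanding maps}. Ergodic Theory Dynam. Systems 17 (1997).
\bibitem{GR} K. Gelfert and M. Rams, \textit{The Lyapunov spectrum of some parabolic systems}. Ergodic Theory Dynam. Systems 29 (2009).
\bibitem{JS} T. Jordan and K. Simon, \textit{Multifractal analysis of Birkhoff averages for some self-affine IFS}. Dyn. Syst. 22 (2007).
\bibitem{KR} A. K\"aenm\"aki and H. Reeve, \textit{Multifractal analysis of Birkhoff averages for typical infinitely generated self-affine sets}. J. Fractal Geom. 1 (2014).
\bibitem{LG} S. Lalley and D. Gatzouras, \textit{Hausdorff and box dimensions of certain self-affine fractals}. Indiana Univ. Math. J. 41 (1992).
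\bibitem{LPTX} J. Li, W. Pan, Y. Tong and D. Xu, \textit{Dimensions of surface repellers and attractors of non-linear planar IFSs} (2026). arXiv:2608.30744.
\bibitem{Lu} N. Luzia, \textit{A variational principle for the dimension for a class of non-conformal repellers}. Ergodic Theory Dynam. Systems 26 (2006).
\bibitem{MS} I. Morris and P. Shmerkin, \textit{On equality of Hausdorff and affinity dimensions, via self-affine measures on positive subsystems}. Trans. Amer. Math. Soc. 371 (2019).
\bibitem{Ol} L. Olsen, \textit{Multifractal analysis of divergence points of deformed measure theoretical Birkhoff averages}. J. Math. Pures Appl. 82 (2003).
\bibitem{Re} H. Reeve, \textit{Multifractal analysis for Birkhoff averages on Lalley--Gatzouras repellers}. Fund. Math. 212 (2011). arXiv:1008.0301.
\bibitem{Si} K. Sigmund, \textit{On dynamical systems with the specification property}. Trans. Amer. Math. Soc. 190 (1974).
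\bibitem{Wh} H. Whitney, \textit{Analytic extensions of differentiable functions defined in closed sets}. Trans. Amer. Math. Soc. 36 (1934).
\end{thebibliography}
\end{document}
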